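\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[inline]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[paper=letterpaper,margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\m}{\mathsf}
\newcommand{\til}{\widetilde}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\lL}{\mathfrak{l}}
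\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\avg}{avg}

\title[Fluctuation exponents of the open KPZ equation in higher dimensions]{Fluctuation exponents of the open KPZ equation in higher dimensions: the relation $\alpha+z=2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the KPZ equation with spatially smooth noise of any fixed strength in a $d$-dimensional box of side $L$, with Neumann data $u\ge0$ or periodic conditions in each direction. Let $W_L$ be the width of the stationary interface. For $d=2$ we prove that the relaxation time is $L^{2+o(1)}/W_L$ and that the asymptotic variance of the height is $L^{-2+o(1)}W_L^3$, and we determine the variance of the height at all times in terms of the widths. These are the Galilean identity $\alpha+z=2$ and Family--Vicsek scaling, in a form that does not assume that exponents exist. For $d\ge3$ we obtain the same relations between exponents whenever the roughness exponent is positive. In every dimension the asymptotic variance is at most $L^{-1/2+o(1)}$. The proofs use no formula for the stationary measure.
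\end{abstract}

\maketitle
{\hypersetup{linkcolor=black}\setcounter{tocdepth}{1}\tableofcontents}

\section{Introduction}

\subsection{The model and main results}
The Kardar--Parisi--Zhang (KPZ) equation
\begin{equation}\label{kpz}
\partial_t\cH=\tfrac12\Delta\cH+\tfrac12|\nabla\cH|^2+\xi-\tfrac12R(0)
\end{equation}
describes an interface growing over a $d$-dimensional substrate \cite{kpz}. Here $\xi$ is a Gaussian noise, white in time, with spatial covariance $R$. For a substrate of side $L$, the basic prediction is the scaling picture of Family and Vicsek \cite{fv}. The interface roughens until a time $L^z$, when its width saturates at $L^\alpha$. Afterwards the height diffuses, with variance $L^{2\alpha-z}$ per unit time. Galilean invariance is expected to force
\[
\alpha+z=2
\]
in every dimension \cite{kpz,mhkz}.

For $d=1$ one has $\alpha=1/2$, so the variance per unit time should be of order $L^{-1/2}$. For white noise, this was proved on a circle by Dunlap, Gu and Komorowski \cite{dgk}, and on an interval in the maximal current phase by Contreras Hip, Das and Zitridis \cite{cdz}. Both proofs start from an explicit stationary measure. For $d\ge2$ none is known, and the value of $\alpha$ comes only from simulations, which give $\alpha\approx0.387$ for $d=2$ \cite{pp}. In this paper we prove the scaling picture without knowing $\alpha$.

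Fix $d\ge2$ and $0\le k\le d$. For integers $L\ge3$, let
\[
D_L:=[0,L]^k\times(\R/L\Z)^{d-k},
\]
with its flat metric $\dist$. Thus $k=d$ is a box, $k=1$ is a slab and $k=0$ is a torus. We impose
\begin{equation}\label{bc}
\partial_n\cH=u\quad\text{on }\partial D_L,
\end{equation}
where $n$ is the inward normal and $u\ge0$ is constant on each face. Such walls do not attract the underlying polymer, so this is the counterpart of the maximal current phase.

Let $\varphi\in C_c^\infty(\R^d)$ be nonnegative, radially nonincreasing, not identically zero, and supported in the ball of radius $1/2$. Its amplitude is arbitrary. We take $\xi=\varphi*\eta$, where $\eta$ is space-time white noise over $\R^k\times(\R/L\Z)^{d-k}$. The function $R=\varphi*\varphi$ is radially nonincreasing, and we also write it as a function of the distance. The solution is defined as $\cH=\log\mathcal Z$, where $\mathcal Z$ solves the It\^o equation
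\begin{equation}\label{she}
\partial_t\mathcal Z=\tfrac12\Delta\mathcal Z+\mathcal Z\xi,\qquad \partial_n\mathcal Z=u\mathcal Z\ \text{ on }\partial D_L.
\end{equation}

Modulo additive constants, $\cH$ has a unique stationary law (see Section \ref{sec:2.1}). Let $\Lambda$ have this law, and write $\avg_A$ for the Lebesgue average over a set $A$. The \emph{width} $W_L$ is defined by
\[
W_L^2:=1+\avg_{x\in D_L}\Var\big(\Lambda(x)-\avg_{D_L}\Lambda\big),
\]
where the $1$ stands for the microscopic scale. For the stationary solution, set
\begin{gather*}
V_L(x,t):=\Var\big(\cH(x,t)-\cH(x,0)\big),\\
\sigma_L^2:=\lim_{t\to\infty}\frac{V_L(x,t)}t,\qquad \mu_L:=\frac{\Ex[\cH(x,t)-\cH(x,0)]}{t}.
\end{gather*}
The \emph{asymptotic variance} $\sigma_L^2$ and the \emph{velocity} $\mu_L$ depend on neither $x$ nor $t$. We write $\mu$ for the velocity on $\R^d$, defined in \eqref{gamma}. Finally, let $\Delta_t$ be the supremum of $\osc(\cH(\cdot,t)-\cH'(\cdot,t))$ over all pairs of solutions driven by the same noise, with arbitrary continuous data at time $0$. Here $\osc=\max-\min$. The \emph{relaxation time} is
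\[
\tau_L:=\inf\{t>0:\Pr(\Delta_t\le1)\ge1/2\}.
\]
Convergence in law takes place on the same time scale; see Remark \ref{r.law}. All asymptotics are as $L\to\infty$ with $d,k,u,\varphi$ fixed.

Our first result concerns two-dimensional interfaces and has no further hypotheses.

\begin{theorem}\label{t.main1}
Let $d=2$.
\begin{enumerate}[label=(\alph*),leftmargin=22pt]
\item The relaxation time and the asymptotic variance satisfy
\[
\tau_L=L^{o(1)}\,\frac{L^2}{W_L},\qquad\qquad\sigma_L^2=L^{o(1)}\,\frac{W_L^3}{L^2}.
\]
\item Uniformly in $t\ge1$ and $x\in D_L$, including boundary points,
\[
1+V_L(x,t)=L^{o(1)}\min_{3\le\ell\le L}\Big(W_\ell^2+t\,\frac{W_\ell^3}{\ell^2}\Big).
\]
\item If $t\ge L^\e\tau_L$ for some fixed $\e>0$, then $(\cH(x,t)-\cH(x,0)-\mu_Lt)/(\sigma_L\sqrt t)$ converges in law to a standard Gaussian.
\end{enumerate}
\end{theorem}

If $W_L=L^{\alpha+o(1)}$, part (a) says that $z$ exists and equals $2-\alpha$. Part (b) then says that the variance is $t^{2\alpha/z}$ for $t\le L^z$ and $tL^{3\alpha-2}$ for $t\ge L^z$, up to a factor $L^{o(1)}$. It therefore covers the sub-relaxation, relaxation and super-relaxation regimes. At $\alpha=1/2$ these expressions become the one-dimensional orders $t^{2/3}$ and $tL^{-1/2}$.

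One inequality in each relation holds in all dimensions, and the one-dimensional exponents are extremal.

\begin{theorem}\label{t.main2}
Let $d\ge2$. Up to a factor $L^{o(1)}$, the width $W_L$ does not depend on $k$ or on $u\ge0$. Moreover $W_L\le L^{1/2+o(1)}$, and
\[
\sigma_L^2\le L^{o(1)}\frac{W_L^3}{L^2},\qquad \tau_L\ge L^{-o(1)}\frac{L^2}{W_L},\qquad 0\le\mu-\mu_L\le L^{o(1)}\frac{W_L^2}{L^2}.
\]
In particular $\sigma_L^2\le L^{-1/2+o(1)}$ and $\tau_L\ge L^{3/2-o(1)}$.
\end{theorem}

For $d=2$ the two theorems give $L^{3/2-o(1)}\le\tau_L\le L^{2+o(1)}$ at every noise strength. For $d\ge3$ and weak noise the interface is smooth, and $\sigma_L^2$ should be of order $L^{-d}$. The reverse inequality for $\sigma_L^2$ is thus expected only in the rough phase. Define the roughness exponent
\[
\alpha:=\limsup_{L\to\infty}\frac{\log W_L}{\log L}\in[0,\tfrac12].
\]

\begin{theorem}\label{t.main3}
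Suppose that $d=2$, or that $d\ge3$ and $\alpha>0$. Along every sequence $L\to\infty$ on which $W_L=L^{\alpha+o(1)}$, all conclusions of Theorem \ref{t.main1} hold, and
\[
\tau_L=L^{2-\alpha+o(1)},\qquad\sigma_L^2=L^{3\alpha-2+o(1)},\qquad\mu-\mu_L=L^{2\alpha-2+o(1)}.
\]
Consequently $z:=\liminf_{L\to\infty}\log\tau_L/\log L$ satisfies $\alpha+z=2$. If $\alpha$ is a limit, then so is $z$.
\end{theorem}

The exponent $2\alpha-2$ for the velocity correction is the prediction of Krug and Meakin \cite{km}; see \cite{kt} for confined geometries.

\subsection{Context}

\subsubsection*{One dimension}
Beyond \cite{dgk,cdz}, much is known for solvable models. We mention the mixing time of open TASEP \cite{schmid}, the periodic directed landscape \cite{acs} and the open KPZ fixed point \cite{ofp}. These works use exact formulas or the planar ordering of paths, neither of which is available here.

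\subsubsection*{Higher dimensions}
On a torus of fixed size, solutions synchronize exponentially fast and the height obeys a central limit theorem \cite{sinai,rosati,gk}; see the survey \cite{gks}. The rates come from compactness or a Doeblin condition and give no polynomial bound in $L$. It is pointed out in \cite{dgk} that for smooth noise in any dimension the variance problem reduces to two functionals of the stationary measure, about which little was known. At fixed noise strength, the variance bounds for directed polymers that we know of improve on the diffusive bound only by a logarithm; see \cite{az}. For $d=2$ there is a detailed theory when the noise strength tends to zero with the scale, including in the critical window \cite{crit}. That regime is different from ours.

\subsubsection*{Scaling relations}
The closest relative of $\alpha+z=2$ is the relation $\chi=2\xi-1$ between the fluctuation and wandering exponents in infinite volume. Chatterjee \cite{cha} proved it for first passage percolation, and Auffinger and Damron \cite{ad} for polymers, assuming that the exponents exist in a strong sense which includes exponential concentration. We make no such assumption. Our statement also involves different quantities: $\tau_L$ requires all solutions to merge, and $\sigma_L^2$ measures fluctuations that accumulate in time. Neither is controlled by the transversal displacement of one polymer.

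\subsection{Proof ideas}

\subsubsection{The one-dimensional argument}
In \cite{dgk,cdz} the height is split into a martingale with variance $t\sigma_L^2$ and a remainder of the size of the width. We use the same decomposition. Those papers then estimate $\sigma_L^2$ as a Brownian functional, and this is the step that we must replace.

\subsubsection{Our proof}
We compare every quantity with one deterministic scale, defined by the equation on $\R^d$.

\subsubsection*{The fluctuation scale}
Let $\gamma(\lambda)$ be the growth rate of the $\lambda$-th moment of the polymer partition function. We define $S(t)$ as the value of $1/\lambda$ at which $t(\gamma(\lambda)-\lambda\mu)$ reaches $1$. Reading exponents from moments of small order is an idea from the replica method \cite{kardar}. We combine fractional moment coarse graining \cite{cv,lacoin}, shear invariance (see for instance \cite{bl}) and a convexity theorem of Chen \cite{chen}, which has been applied to polymers in the critical window in \cite{crit,lx}. The outcome is that the logarithm of the propagator is within $L^{o(1)}S(t)$ of a parabola. This gives one inequality in each relation.

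\subsubsection*{Lower bounds}
At a suitable scale we construct local increasing events, of probability $L^{-o(1)}$, on which a polymer can gain about $S(t)$ by staying near a given cube. By stationarity, such a route beats the free energy on average when it is placed at the maximum of the sum of two independent stationary profiles. Bessel's inequality then bounds the variance from below. This is a coarse-grained form of the arguments of Wehr--Aizenman \cite{wa} and Newman--Piza \cite{np}. For $d=2$ the resulting bound does not depend on the size of the cubes, which is why Theorem \ref{t.main1} holds for all $L$.

\subsubsection*{Relaxation}
If two polymers in the same environment could avoid each other, their free energies would fluctuate independently. Yet these free energies differ by about the width at most. Hence the polymers must meet once $\sigma_L\sqrt t\gg W_L$. We make this precise by using Kahane's inequality in place of the van den Berg--Kesten inequality. (A positive temperature version of the latter for $d=1$ is proved in \cite{ghz}.) We then show that polymers which meet often forget their starting points. This last estimate also bounds the width, through Gaussian integration by parts. The use of integration by parts with a cancellation between two polymers is inspired by Gu and Quastel \cite{gq}.

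\subsection{Limitations and other phases}
We do not compute $\alpha$, and we do not prove that it is a limit or that it is positive. For $d\ge3$ and $\alpha=0$ the scaling relations remain one-sided. Our estimates lose factors $L^{o(1)}$, whereas those of \cite{dgk,cdz} are sharp up to constants. We also do not treat $u<0$. A strongly attractive wall should bind the polymer and reduce the dimension of the problem, in analogy with the low and high density phases.

\subsection*{Outline}
Section \ref{sec:2} contains the estimates on the propagator. In Section \ref{sec:3} we prove the main theorems assuming three propositions, which are established in Sections \ref{sec:4} and \ref{sec:5}. Appendix \ref{app} proves two moment bounds.

\section{Estimates for the propagator and the stationary measure}\label{sec:2}

Constants $C,c>0$ may depend on $d,k,u,\varphi$ and on fixed parameters such as $\e$ and $\delta$. We always take $L$ large. We write $\|\cdot\|_p$ for the norm of $L^p(\Pr)$ and set
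\[
\lL:=(\log L)^{2/3}.
\]
An event holds \emph{with overwhelming probability} (w.o.p.) if, for every $A$, its complement has probability $O(L^{-A})$, uniformly in the remaining parameters.

\subsection{Polymers and Gaussian inequalities}\label{sec:2.1}

Let $\cK_{s,t}(x,y)$ be the propagator of \eqref{she} from $(x,s)$ to $(y,t)$, and put $\cK_t=\cK_{0,t}$. It is continuous and positive, and satisfies the Chapman--Kolmogorov equation. By time reversal, $\cK_t$ has the same law as its transpose. We write $f\cK_t$ and $\cK_tf$ for its action in the first and second variable.

By Birkhoff's theorem \cite{birk}, each of the i.i.d.\ kernels $\cK_{n,n+1}$ strictly contracts the distance $\osc\log(f/f')$. So the profile started at time $-n$ converges as $n\to\infty$, and the stationary law exists and is unique, as in \cite{sinai,rosati,gk}. We call $\rho=e^\Lambda/\int e^\Lambda$ the stationary density.

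Call the hyperplanes $\{x_i\in L\Z\}$, $i\le k$, \emph{walls}. Let $\mathcal G$ be the group generated by the reflections in the walls and by the translations by $L$ in the other coordinates, and let $\pi:\R^d\to D_L$ be the quotient map. Then $\dist(\pi x,\pi y)=\min_{\mathsf g\in\mathcal G}|x-\mathsf gy|$. For a path $X:[0,t]\to\R^d$ let
\[
\til H(X):=\int_0^t\xi(\pi X_s,s)\,ds-\tfrac12R(0)t.
\]
Let $H(X)$ be the same quantity for the noise on $\R^d$, without $\pi$. Since $R$ is nonincreasing,
\begin{equation}\label{cov}
O(X,Y):=\Cov(\til H(X),\til H(Y))=\int_0^tR(\dist(\pi X_s,\pi Y_s))\,ds\ge\Cov(H(X),H(Y)).
\end{equation}
A family of paths in $[0,L]^k\times\R^{d-k}$ is \emph{interior} if the paths avoid the walls and, at each time, lie within $L/2$ of each other. On an interior family, $\til H$ and $H$ have the same law.

Under $\E_{x,y}$, let $X_s=x+\frac st(y-x)+B_s$, where $B$ is a Brownian bridge from $0$ to $0$ on $[0,t]$. For $r\in(0,\infty]$ define
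\[
F_t^r(x,y):=\log\E_{x,y}\big[e^{H(X)};\ \textstyle\sup|B|\le r\big],
\]
and define $\til F_t^r$ in the same way from $\til H$. We omit $r$ when it is infinite. With $p_t$ the heat kernel on $\R^d$, the Feynman--Kac formula reads
\begin{equation}\label{fk}
\cK_t(x,y)=\sum_{\mathsf g\in\mathcal G}p_t(x-\mathsf gy)\,\E_{x,\mathsf gy}\big[e^{\til H(X)-\Gamma(X)}\big]\le\sum_{\mathsf g\in\mathcal G}p_t(x-\mathsf gy)\,e^{\til F_t(x,\mathsf gy)}.
\end{equation}
Here $\Gamma\ge0$ is the local time of $X$ on the walls, weighted by $u$. For lower bounds we lift $x,y$ to $[0,L]^k\times\R^{d-k}$, with $|x-y|=\dist(x,y)$ unless the lift is already specified, and use
\[
\cK_t(x,y)\ge\cK_t^r(x,y):=p_t(x-y)\,\E_{x,y}\big[e^{\til H(X)-\Gamma(X)};\ \textstyle\sup|B|\le r\big].
\]

We need four tools. In the first two, $G$ is a Gaussian field with bounded variance and $\Ex e^{G}=1$, $\nu$ is a finite measure, and $Z=\int e^G\,d\nu$.

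\begin{enumerate}[label=(G\arabic*),leftmargin=32pt]
\item\label{G1} \emph{Kahane's inequality} \cite{kahane}. If $\Phi$ is concave and nonnegative on $[0,\infty)$, then $\Ex\Phi(Z)$ does not increase when the covariance of $G$ is increased pointwise.
\item\label{G2} \emph{Chen's convexity theorem} \cite[Theorem 1]{chen}. If $F$ is a convex function of a Gaussian vector and has all exponential moments, then $\lambda\mapsto\lambda^{-1}\log\Ex e^{\lambda F}$ is convex on $\R$. Its value at $0$ is $\Ex F$, and its slope there is $\frac12\Var F$. We apply this to $F=\log Z$.
\item\label{G3} \emph{Harris' inequality} \cite{harris}. Square integrable increasing functions of $\eta$ are nonnegatively correlated. All our partition functions are increasing, since $\varphi\ge0$.
\item\label{G4} \emph{Shear invariance.} On $\R^d$, the noise $\xi(x+b_s,s)$ has the law of $\xi$ for every deterministic continuous path $b$. In particular $F_t^r$ is a stationary field on $\R^{2d}$.
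\end{enumerate}
Both \ref{G2} and \ref{G3} extend from finite dimensions by conditioning on the integrals of $\eta$ over finitely many dyadic cubes and using martingale convergence.

\subsection{The fluctuation scale}

The variable $e^{F_{t+s}(0,0)}$ is an average, over the position at time $t$, of products of two independent factors. By \ref{G4} these have the laws of $e^{F_t(0,0)}$ and $e^{F_s(0,0)}$. Jensen's inequality shows that $\Ex F_t(0,0)$ and $\log\Ex e^{\lambda F_t(0,0)}$, for $0<\lambda\le1$, are superadditive in $t$. So the limits
\begin{equation}\label{gamma}
\mu:=\lim_{t\to\infty}\tfrac1t\Ex F_t(0,0),\qquad\gamma(\lambda):=\lim_{t\to\infty}\tfrac1t\log\Ex e^{\lambda F_t(0,0)}
\end{equation}
exist and are suprema. By \eqref{cov}, \ref{G1} and \eqref{fk}, for $t\ge1$, $w\in\R^{2d}$ and $x\in D_L$,
\begin{equation}\label{mom}
\Ex e^{\lambda\til F_t(w)}\le\Ex e^{\lambda F_t(w)}\le e^{t\gamma(\lambda)},\qquad\Ex\,\cK_t(x,x)^\lambda\le C\Big(1+\frac t{\lambda L^2}\Big)^{d/2}e^{t\gamma(\lambda)}.
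\end{equation}

Let $g(\lambda):=\gamma(\lambda)-\lambda\mu\ge0$. By \ref{G2}, $g(\lambda)/\lambda$ is convex on $[0,1]$ with value $0$ at $0$. Hence $g$ is continuous on $(0,1)$ and $g(\lambda)/\lambda^2$ is nondecreasing. For $t\ge1$ define
\[
S(t):=\min\{S\ge2:\ t\,g(1/S)\le1\}.
\]
The monotonicity of $g(\lambda)/\lambda^2$ gives
\begin{equation}\label{Sreg}
S(s)\le S(t)\le\sqrt{t/s}\,S(s)\qquad(1\le s\le t).
\end{equation}

The next two lemmas are proved in Appendix \ref{app}.

\begin{lemma}\label{l.reg}
Let $t\ge1$ and $r\in(0,\infty]$. If $\Omega$ is the oscillation of $F_t^r$ or of $\til F_t^r$ on a cube of side $a\le1$ in $\R^{2d}$, then $\Pr(\Omega>yta)\le2e^{-cy^2}$ for all $y>0$.
\end{lemma}

\begin{lemma}\label{l.frac}
There is $C_0\ge1$ with the following property. Let $t\ge1$, $0<\lambda\le1$ and $r\ge C_0\sqrt{t/\lambda}$. Then
\begin{equation}\label{frac1}
\Ex e^{\lambda F_t^r(0,0)}\ge c\,(\lambda t^{-5})^{d/2}e^{t\gamma(\lambda)}.
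\end{equation}
If $Q,Q'\subset\R^d$ are cubes of side $a$, where $1\le a\le t\wedge\sqrt{t/\lambda}$, then
\begin{equation}\label{frac2}
\Ex\big(\avg_{Q\times Q'}e^{F_t^r}\big)^\lambda\ge c\,t^{-6d\lambda}(\lambda a^2/t)^{d/2}e^{t\gamma(\lambda)}.
\end{equation}
\end{lemma}

For large $L$, define $T_L$ and $S_L$ by
\begin{equation}\label{TL}
C_0\sqrt{2T_LS(T_L)}=L/4,\qquad S_L:=S(T_L).
\end{equation}
Thus $T_LS_L$ is a constant multiple of $L^2$, and $cL^{4/3}\le T_L\le L^2$. These quantities depend on neither $k$ nor $u$.

\begin{lemma}\label{l.one}
Let $1\le t\le T_L$, $\lambda=1/S(t)$ and $r\ge C_0\sqrt{2tS(t)}$. For every $w\in\R^{2d}$,
\[
\Ex e^{\lambda(\til F_t(w)-\mu t)}\le e,\qquad\Ex e^{-\frac\lambda2(F_t^r(w)-\mu t)}\le L^C.
\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{mom}. Let $\phi(\theta)=\theta^{-1}\log\Ex e^{\theta(F_t^r(w)-\mu t)}$. Then $\phi(\lambda)\le1/\lambda$ by \eqref{mom}, and $\phi(\lambda/2)\ge-C\lambda^{-1}\log L$ by \eqref{frac1}. By \ref{G2},
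\[
\phi(-\lambda/2)\ge3\phi(\lambda/2)-2\phi(\lambda)\ge-C\lambda^{-1}\log L.\qedhere
\]
\end{proof}

\subsection{Two-sided bounds for the propagator}

Define
\[
\Theta_t:=\sup_{x,y\in D_L}\Big|\log\cK_t(x,y)-\mu t+\frac{\dist(x,y)^2}{2t}\Big|.
\]

\begin{proposition}\label{p.ker}
For $1\le t\le T_L$ and $A\ge1$,
\begin{equation}\label{ker}
\Pr\big(\Theta_t>CA\,S(t)\log(2t)\log(AL)\big)\le L^{-A}.
\end{equation}
The lower bound on $\cK_t$ contained in \eqref{ker} also holds for $\cK_t^r$ with $r=C_1\sqrt{tS(t)}$, for a suitable constant $C_1$. Moreover $\Theta_1\le\lL$ w.o.p.
\end{proposition}

\begin{proof}
\textbf{Step 1. Upper bound.} Cover $\R^{2d}$ by cubes of side $1/t$. Apply Lemma \ref{l.one} and Markov's inequality at one corner of each cube, and Lemma \ref{l.reg} to the oscillation. A union bound shows that, with probability at least $1-L^{-A-1}$,
\[
\til F_t(w)-\mu t\le K\log(L+|w|)\quad\text{for all }w,\qquad\text{where }K:=CA\,S(t).
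\]
Insert this in \eqref{fk} and write $q=|x-\mathsf gy|$. Boundedly many terms have $q\le2\sqrt dL$, and each of them is at most $e^{\mu t-\dist(x,y)^2/2t}(CL)^K$. For the others, $q^2\ge\dist(x,y)^2+q^2/2$ and $e^{-q^2/8t}(Cq)^K\le(AL)^{CK}$. Also $\sum_{\mathsf g}e^{-q^2/8t}\le C$, because $t\le L^2$. This proves the upper bound.

For $t=1$, Jensen's inequality gives $\Ex e^{p\til F_1(w)}\le e^{Cp^2}$ for $p\ge1$. So w.o.p.\ $\til F_1(w)\le\log^{3/5}(L+|w|)$ for all $w$, and the same summation gives the upper half of $\Theta_1\le\lL$.

\medskip
\noindent\textbf{Step 2. Lower bound for $1\le t\le3$.} By Jensen's inequality,
\[
\log\cK_t^1(x,y)+\frac{|x-y|^2}{2t}\ge\E_{x,y}\big[\til H(X)-\Gamma(X)\ \big|\ \textstyle\sup|B|\le1\big]-C.
\]
The path can meet at most $2k$ walls, and the expected local time of a bridge of bounded duration at any level is bounded. So the conditional mean of $\Gamma$ is at most $C$. The conditional mean of $\til H$ is a Gaussian field in $(x,y)$ with bounded mean and variance, and it is Lipschitz in $L^2(\Pr)$. With probability at least $1-L^{-A-2}$, it is therefore at least $-C\sqrt{A\log L}$ for all $|x|,|y|\le4\sqrt dL$. This is the lower bound for $t\le3$. The choice $A=\log^{1/5}L$ completes the proof that $\Theta_1\le\lL$ w.o.p.

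\medskip
\noindent\textbf{Step 3. Lower bound for $t>3$.} We move away from the walls in dyadic stages. Split $[0,t]$ into an even number $n\le C\log t$ of intervals of lengths $t_i=b2^{\min(i-1,n-i)}$, where $b\in[1,3]$. Put $r_i=C_0\sqrt{2t_iS(t)}\le L/4$.

For $0<i<n$, take the point of the straight path from $x$ to $y$ at time $t_1+\dots+t_i$. Let $x_i$ be the nearest point at distance at least $\max(r_i,r_{i+1})+C$ from the walls. Let $z_0=x$ and $z_n=y$, and let $z_i$ range over the unit ball around $x_i$. Each $z_i$ is within $C\min(r_i,r_{i+1})$ of the straight path. The deviation vanishes at both ends, so the cross terms cancel in
\[
\sum_{i=1}^n\frac{|z_i-z_{i-1}|^2}{2t_i}\le\frac{|x-y|^2}{2t}+CnS(t).
\]

For $1<i<n$, the tube of radius $r_i$ around the segment from $z_{i-1}$ to $z_i$ is interior, and it stays so if the endpoints are moved by a bounded amount. Use Lemmas \ref{l.one} and \ref{l.reg} as in Step 1. With probability at least $1-L^{-A-2}$, the kernel of the $i$-th interval satisfies
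\[
\log\cK_{t_i}^{r_i}(z_{i-1},z_i)\ge\mu t_i-\frac{|z_i-z_{i-1}|^2}{2t_i}-CA\,S(t)\log L
\]
for all such endpoints. For $i=1$ and $i=n$, Step 2 gives the same bound with radius $1$. Multiply these bounds and integrate over the $z_i$. All the paths used stay within $C_1\sqrt{tS(t)}$ of the straight path.
\end{proof}

Two consequences will be used repeatedly. For $1\le t\le T_L$ and fixed $p$,
\begin{equation}\label{theta}
\|\Theta_t\|_p\le CS(t)\log(2t)\log L,\qquad\Theta_t\le\lL^2S(t)\log(2t)\ \text{ w.o.p.}
\end{equation}
For $t\ge T_L$ and every $f>0$, the oscillation of $\log\cK_tf$ is at most $2\Theta_{T_L}+CS_L$. The same holds for $\log f\cK_t$, with $\Theta_{T_L}$ computed on the last $T_L$ units of time. In particular,
\begin{equation}\label{osc}
\|\osc\Lambda\|_p\le CS_L\log^2L.
\end{equation}

\subsection{Modulus of continuity of the profiles}

\begin{lemma}\label{l.mod}
Let $1\le t\le T_L$. W.o.p., for all $f>0$ the function $h=\log(f\cK_{-T_L,0})$ satisfies
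\[
|h(x)-h(y)|\le C\lL^2S(t)\log^2(2t)+\frac{\dist(x,y)^2}{4t}\qquad(x,y\in D_L).
\]
By time reversal, the same is true for $h=\log(\cK_{T_L}f)$.
\end{lemma}

\begin{proof}
Extend $h$ to $\R^d$ through $\pi$, and let $\omega(r)=\sup_{|x-y|\le r}|h(x)-h(y)|$. Define $t_j$ by $t_jS(t_j)=4^jtS(t)$, and put $r_j=2^j\lL\sqrt{tS(t)}$. By \eqref{Sreg}, $t_j\le4^jt$ and $S(t_j)\le4^{j/3}S(t)$. Let $J$ be the first index with $t_J>T_L$.

For $j<J$, apply \eqref{theta} to $\cK_{-t_j,0}$. Up to an error $\lL^2S(t_j)\log(2t_j)$, the function $h$ has the form
\[
\psi(y)=\log\int f'(x)\,e^{-\dist(x,\pi y)^2/2t_j}\,dx.
\]
Since $|y|^2-\dist(x,\pi y)^2$ is a maximum of affine functions of $y$, the function $\psi(y)+|y|^2/2t_j$ is convex. Hence $2(\psi(x+y)-\psi(x))\le\psi(x+2y)-\psi(x)+|y|^2/t_j$, which gives
\[
2\omega(r_j)\le\omega(r_{j+1})+C\lL^2S(t_j)\log(2t_j).
\]
Also $\omega(r_J)\le\osc h\le C\lL^2S(t_J)\log(2t_J)$ w.o.p. As $4^{1/3}<2$, iteration yields $\omega(r_0)\le C\lL^2S(t)\log(2t)$. The lemma follows from $\omega(r)\le(1+r/r_0)\omega(r_0)$ and Young's inequality.
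\end{proof}

\section{Proof of Theorems \ref{t.main1}, \ref{t.main2} and \ref{t.main3}}\label{sec:3}

We first decompose the height and prove the inequalities that follow directly from Section \ref{sec:2}. We then state the remaining estimates and deduce the theorems. In this section and the next, $\cH$ is the stationary solution, normalized by $e^{\cH(\cdot,0)}=\rho$.

\subsection{Decomposition of the height}

Following \cite{dgk,cdz}, let $\rho'$ be an independent stationary density and define
\[
\cX(f):=\Ex_{\rho'}\log\int f\rho',\qquad\cM_t:=\cX(\rho\cK_t)-\cX(\rho)-\mu_Lt.
\]
Let $N_t$ be $\log\iint\cK_t$ minus its mean.

\begin{proposition}\label{p.dec}
The process $\cM$ is a martingale with stationary increments, and $\Ex\cM_t^2=\sigma_L^2t$. For all $x\in D_L$ and $t\ge T_L$,
\begin{gather}
\|\cH(x,t)-\cH(x,0)-\mu_Lt-\cM_t\|_4+\|N_t-\cM_t\|_4\le CS_L\log^2L,\label{dec1}\\
\|\cM_t\|_4\le C\sqrt{t/T_L}\,S_L\log^2L,\qquad|\mu-\mu_L|\,T_L\le CS_L\log^2L.\label{dec2}
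\end{gather}
\end{proposition}

\begin{proof}
By stationarity, $\Ex\log\int\rho\cK_t=\mu_Lt$. By time reversal, $\cK_t\rho'$ is a stationary density multiplied by a factor whose logarithm has mean $\mu_Lt$. Hence $\Ex\cX(f\cK_t)=\cX(f)+\mu_Lt$ for deterministic $f$. So $\cM$ is a martingale. Its increments are stationary, so $\Ex\cM_t^2$ is linear in $t$.

Each of $\cX(f)$, $\log f(x)$ and $\log\avg f$ lies between the minimum and the maximum of $\log f$. The difference $\log\int\rho\cK_t-\log\iint\cK_t$ lies between the minimum and the maximum of $\log\rho$. So \eqref{dec1} follows from \eqref{osc}, and it identifies the slope of $\Ex\cM_t^2$ as $\sigma_L^2$.

Finally, $\log\rho\cK_{T_L}$ is everywhere within $\Theta_{T_L}+CS_L$ of $\mu T_L$, and $|\cX(\rho)|\le d\log L+\osc\Lambda$. Thus $\|\cM_{T_L}+(\mu_L-\mu)T_L\|_4\le CS_L\log^2L$. Taking the mean, and then using Burkholder's inequality, gives \eqref{dec2}.
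\end{proof}

Set
\[
\mathcal V_L(t):=S(t\wedge T_L)^2\,(1+t/T_L).
\]

\begin{proposition}\label{p.easy}
Uniformly in $x\in D_L$ and $t\ge1$, we have $V_L(x,t)\le L^{o(1)}\mathcal V_L(t)$. Moreover
\[
W_L\le L^{o(1)}S_L,\qquad\sigma_L^2\le L^{o(1)}\frac{S_L^2}{T_L},\qquad\tau_L\ge L^{-o(1)}T_L,\qquad0\le\mu-\mu_L\le L^{o(1)}\frac{S_L}{T_L},
\]
and for $0<\lambda\le1$,
\begin{equation}\label{extra}
\sigma_L^2\ge cL^{-d},\qquad\mu-\mu_L\ge\frac\lambda2\sigma_L^2-\frac{g(\lambda)}\lambda.
\end{equation}
\end{proposition}

\begin{proof}
The upper bounds on $W_L$, $\sigma_L^2$ and $\mu-\mu_L$, and on $V_L(x,t)$ for $t\ge T_L$, follow from \eqref{osc} and Proposition \ref{p.dec}. For $t\le T_L$, the quantity $\cH(x,t)-\cH(x,0)-\mu t$ is within $\Theta_t$ of
\[
\log\int e^{\Lambda(y)-\Lambda(x)-\dist(x,y)^2/2t}\,dy.
\]
By Lemma \ref{l.mod}, this has absolute value at most $L^{o(1)}S(t)$ w.o.p. Its absolute value is always at most $\osc\Lambda+C\log L$, so the exceptional event is negligible by \eqref{osc}.

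For the relaxation time, note that
\begin{equation}\label{cross}
\Delta_t=\sup_{x,x',y,y'}\log\frac{\cK_t(x,y)\cK_t(x',y')}{\cK_t(x,y')\cK_t(x',y)},
\end{equation}
and that $\Delta_t$ is nonincreasing. Take $t=T_L/\log^3L$, $y=x$, $y'=x'$ and $\dist(x,x')=L/2$. By \eqref{theta}, w.o.p.\ $\Delta_t\ge L^2/4t-4\Theta_t\ge cS_L\log^3L$. Thus $\tau_L\ge t$.

Adding a constant to $\eta$ on the $1$-neighbourhood of $D_L$ during $[0,t]$ shifts $\cH(\cdot,t)$ by that constant times $t\int\varphi$. The corresponding Gaussian coordinate therefore enters $\cH(x,t)$ additively, and it contributes a variance of at least $ctL^{-d}$. This is the first bound in \eqref{extra}.

For fixed $L$, the difference $\log\cK_t(x,x)-\cH(x,t)$ is bounded in $L^2(\Pr)$ as $t\to\infty$. By \ref{G2},
\[
\Ex\log\cK_t(x,x)+\tfrac\lambda2\Var\log\cK_t(x,x)\le\tfrac1\lambda\log\Ex\,\cK_t(x,x)^\lambda.
\]
Divide by $t$, let $t\to\infty$ and use \eqref{mom} to get the second bound in \eqref{extra}. Letting $\lambda\to0$ shows that $\mu_L\le\mu$.
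\end{proof}

\begin{remark}\label{r.law}
At time $T_L/\log^3L$, the narrow wedge profile has oscillation at least $cS_L\log^3L$ w.o.p. By \eqref{osc}, its law is then asymptotically singular to the stationary law. After time $\tau_L$, with probability at least $1/2$, every solution is within $1$ of the stationary one modulo constants. So Theorems \ref{t.main1} and \ref{t.main3} also give the time scale of convergence in law.
\end{remark}

\subsection{Proof of the main theorems}

The next three propositions contain the main work. The first is proved in Section \ref{sec:4} and the other two in Section \ref{sec:5}.

\begin{proposition}\label{p.low}
Fix $\e\in(0,\frac1{10})$. Let $t\in[1,T_L]$ satisfy $S(t)\ge L^{4\e}$. There is $t_*\in[1,L^{-\e}t]$ such that $S_*:=S(t_*)\ge L^{-3\e}S(t)$ and, for all $x\in D_L$ and $t'\ge t$,
\begin{equation}\label{low}
\sigma_L^2\ge L^{-o(1)}\frac{S_*^3}{L^2}\Big(\frac{t_*S_*}{L^2}\Big)^{\frac d2-1},\qquad V_L(x,t')\ge L^{-o(1)}S_*^2,\qquad W_L\ge L^{-o(1)}S_*.
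\end{equation}
The $o(1)$ terms are uniform in $t$, $t'$ and $x$.
\end{proposition}

\begin{proposition}\label{p.sync}
Fix $\delta>0$. If $\sigma_L^2\ge L^{-\delta}S_L^2/T_L$, then w.o.p.\ $\Delta_t\le L^{-10}$ for $t=L^{50\delta}T_L$.
\end{proposition}

\begin{proposition}\label{p.width}
If $k=0$, then $W_L\le L^{1/2+o(1)}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t.main2}]
If $S_L\ge L^{4\e}$, Proposition \ref{p.low} with $t=T_L$ gives $W_L\ge L^{-4\e}S_L$. Otherwise the same bound holds because $W_L\ge1$. Together with Proposition \ref{p.easy}, this gives
\begin{equation}\label{WS}
W_L=L^{o(1)}S_L.
\end{equation}
Since $S_L$ depends on neither $k$ nor $u$, the theorem follows from \eqref{TL} and Propositions \ref{p.easy} and \ref{p.width}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t.main1} and \ref{t.main3}]
\textbf{Step 1. The asymptotic variance.} We claim that in the setting of either theorem,
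\begin{equation}\label{key}
\sigma_L^2=L^{o(1)}S_L^3/L^2=L^{o(1)}S_L^2/T_L.
\end{equation}
Only the lower bound remains to be shown. Let $d=2$. If $S_L\ge L^{4\e}$, then \eqref{low} with $t=T_L$ gives $\sigma_L^2\ge L^{-10\e}S_L^3/L^2$. Otherwise \eqref{extra} gives $\sigma_L^2\ge cL^{-12\e}S_L^3/L^2$. As $\e$ is arbitrary, \eqref{key} follows.

Now consider the setting of Theorem \ref{t.main3}, and put $\beta=\alpha/(2-\alpha)\le1/3$. By \eqref{WS}, \eqref{TL} and $T_{\ell+1}\le4T_\ell$,
\begin{equation}\label{beta}
S(t)\le t^{\beta+o(1)}\ \text{ as }t\to\infty,\qquad S_L=T_L^{\beta+o(1)}\ \text{ along the given sequence}.
\end{equation}
If $\alpha>0$ and $\e$ is small, Proposition \ref{p.low} applies with $t=T_L$. By \eqref{beta}, the bound $S_*\ge L^{-3\e}S_L$ forces $t_*\ge L^{-3\e/\beta-o(1)}T_L$. So \eqref{low} gives $\sigma_L^2\ge L^{-C\e}S_L^3/L^2$, with $C$ independent of $\e$. This proves \eqref{key}.

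Proposition \ref{p.sync} now applies for every $\delta>0$. With Proposition \ref{p.easy} we get $\tau_L=L^{o(1)}T_L$. By \eqref{WS}, this proves Theorem \ref{t.main1}(a).

\medskip
\noindent\textbf{Step 2. The variance at all times.} Proposition \ref{p.low}, applied at time $t\wedge T_L$, gives $1+V_L(x,t)\ge L^{-o(1)}S(t\wedge T_L)^2$. For $t\ge T_L$, combining this with \eqref{dec1} gives
\[
\sigma_L^2t\le2V_L(x,t)+L^{o(1)}S_L^2\le L^{o(1)}(1+V_L(x,t)).
\]
So by \eqref{key} and Proposition \ref{p.easy}, $1+V_L(x,t)=L^{o(1)}\mathcal V_L(t)$ for all $t\ge1$.

It remains to compare $\mathcal V_L(t)$ with the minimum in (b). Fix $\ell_0$ such that $T_\ell$ is defined for $\ell\ge\ell_0$. The terms with $\ell<\ell_0$ are at least $ct\ge c\mathcal V_L(t)$. By \eqref{WS}, the others equal $L^{o(1)}S_\ell^2(1+t/T_\ell)$. Since $S(s)$ is nondecreasing and $S(s)^2/s$ is nonincreasing, $S_\ell^2(1+t/T_\ell)\ge\mathcal V_L(t)/2$. The reverse bound holds up to a constant for the least $\ell\in[\ell_0,L]$ with $T_\ell\ge t$, or for $\ell=L$ if there is none. This proves (b).

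\medskip
\noindent\textbf{Step 3. The Gaussian limit.} Split $[0,t]$ into $n=\lceil L^{\e/4}\rceil$ equal intervals, and let $N^{(j)}$ be the copy of $N_{t/n}$ on the $j$-th one. These variables are i.i.d. By \eqref{dec1}, their sum differs from $\cH(x,t)-\cH(x,0)-\mu_Lt$ by at most $CnS_L\log^2L$ in $L^2(\Pr)$. This is negligible compared with $\sigma_L\sqrt t\ge L^{\e/2-o(1)}S_L$. By \eqref{dec1}, \eqref{dec2} and \eqref{key},
\[
\|N^{(1)}\|_2=(1+o(1))\,\sigma_L\sqrt{t/n},\qquad\|N^{(1)}\|_4\le L^{o(1)}\|N^{(1)}\|_2.
\]
Lyapunov's central limit theorem gives (c).

\medskip
\noindent\textbf{Step 4. The velocity.} In the setting of Theorem \ref{t.main3}, take $t=L^\e T_L$ and $\lambda=1/S(t)$ in \eqref{extra}:
\[
\mu-\mu_L\ge\frac1{S(t)}\Big(\frac{\sigma_L^2}2-\frac{S(t)^2}t\Big).
\]
By \eqref{beta} and \eqref{key}, $S(t)^2/t\le L^{-\e/3+o(1)}\sigma_L^2$. Also $S(t)\le L^{\e/2}S_L$. Thus $\mu-\mu_L\ge L^{-\e}S_L/T_L$, which matches Proposition \ref{p.easy}.

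Finally, Theorem \ref{t.main2} gives $z\ge2-\alpha$, and Step 1 shows that this value is attained along every sequence that realizes $\alpha$.
\end{proof}

\section{Lower bounds for the asymptotic variance and the width}\label{sec:4}

In this section we prove Proposition \ref{p.low}. Section \ref{sec:4.1} reduces it to the existence of certain local events, and Section \ref{sec:4.2} constructs them.

\subsection{Proof of Proposition \ref{p.low}}\label{sec:4.1}

\begin{proposition}\label{p.plant}
Under the assumptions of Proposition \ref{p.low}, there is $t_*\in[1,L^{-\e}t]$ with $S_*=S(t_*)\ge L^{-3\e}S(t)$, and there are numbers
\[
v=L^{o(1)}t_*,\qquad a=L^{o(1)}\sqrt{t_*S_*},\qquad a\ge1,\quad L/a\in\Z,
\]
with the following property. For each cube $Q$ in the partition of $D_L$ into cubes of side $a$, there is an increasing event $\m A_Q$ such that, uniformly in $Q$,
\begin{enumerate}[label=(\roman*),leftmargin=26pt]
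\item $\Pr(\m A_Q)\ge L^{-o(1)}$;
\item $\m A_Q$ depends only on $\eta$ during $[0,v]$ and within distance $L^{o(1)}a$ of $Q$;
\item on $\m A_Q$, we have $\cK_v(x,y)\ge e^{\mu v+S_*}$ for all $x,y\in Q$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{p.low}]
\textbf{Step 1. Two preliminary bounds.} For a square integrable $G$, write
\[
\partial_QG:=\Ex[G\mid\m A_Q]-\Ex G.
\]
This vanishes if $G$ is determined by the initial data. By (ii), the cubes can be divided into $L^{o(1)}$ classes so that the events in each class are independent. Their centered indicators are then orthogonal. Bessel's inequality in each class, together with (i), gives
\begin{equation}\label{bessel}
\sum_Q(\partial_QG)^2\le L^{o(1)}\Var G.
\end{equation}

Next, apply the definition of $\Theta_1$ to the last unit of time before $0$. It shows that $\log\rho$ varies by at most $2\Theta_1+C$ on balls of radius $1/L$. Writing $\rho(Q)=\int_Q\rho$, we get from \eqref{theta} that
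\begin{equation}\label{local}
\Ex\max_Q\max_{x\in Q}\big(\log\rho(x)-\log\rho(Q)\big)\le C\log L.
\end{equation}
Note that $S_*\ge L^\e$, so errors of order $\log L$ are negligible compared with $S_*$.

\medskip
\noindent\textbf{Step 2. The asymptotic variance.} Let
\[
F:=\log\int(\rho\cK_v)\,\rho',\qquad Y_Q:=\log\big(\rho(Q)\rho'(Q)\big)+\mu v+S_*.
\]
By (iii), $F=F\vee Y_Q$ on $\m A_Q$. Given $\rho$ and $\rho'$, the variable $F\vee Y_Q$ is increasing in $\eta$. So \ref{G3} yields
\[
\partial_Q\cM_v=\partial_QF\ge\Ex[F\vee Y_Q]-\Ex F=\Ex(Y_Q-F)_+.
\]
Stationarity gives the exact mean $\Ex F=\mu_Lv+\Ex\log\int\rho\rho'$. Applying \eqref{local} to $\rho$ and $\rho'$ at the maximizer of $\rho\rho'$ gives
\[
\Ex\max_QY_Q\ge\Ex\log\int\rho\rho'+\mu v+S_*-C\log L.
\]
Since $\mu\ge\mu_L$, we conclude that
\[
\sum_Q\partial_Q\cM_v\ge\Ex\big[\max_QY_Q-F\big]\ge S_*/2.
\]
There are $(L/a)^d$ cubes. By the Cauchy--Schwarz inequality and \eqref{bessel},
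\[
\sigma_L^2v=\Var\cM_v\ge L^{-o(1)}S_*^2\,(a/L)^d.
\]
This is the first bound in \eqref{low}.

\medskip
\noindent\textbf{Step 3. The variance at a point.} For $x\in Q$, on $\m A_Q$ we have
\begin{equation}\label{gain}
\cH(x,v)\ge\log\rho(Q)+\mu v+S_*,
\end{equation}
whereas $\Ex\cH(x,v)=\Ex\log\rho(x)+\mu_Lv$. By \eqref{local}, $\partial_Q\cH(x,v)\ge S_*/2$. Since $v\le t\le t'$, we may apply \eqref{bessel} to $G=\cH(x,v)-\cH(x,v-t')$, whose second term is independent of $\m A_Q$. This gives the second bound in \eqref{low}.

\medskip
\noindent\textbf{Step 4. The width.} By Jensen's inequality and $a\ge1$, we have $\log\rho(Q)\ge\avg_Q\log\rho$. So \eqref{gain} gives $\partial_Q\avg_Q\cH(\cdot,v)\ge S_*$.

On the other hand, Proposition \ref{p.easy} and \eqref{Sreg} show that $\avg_{D_L}(\cH(\cdot,v)-\cH(\cdot,0))$ has variance at most $L^{o(1)}S_*^2$. By \eqref{bessel}, only $L^{o(1)}$ cubes can have $\partial_Q\avg_{D_L}\cH(\cdot,v)>S_*/2$. The number of cubes is at least $L^{\e-o(1)}$. So for at least half of them, another use of \eqref{bessel} gives
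\[
\avg_{x\in Q}\Var\big(\Lambda(x)-\avg_{D_L}\Lambda\big)\ge\Var\big(\avg_Q\Lambda-\avg_{D_L}\Lambda\big)\ge L^{-o(1)}S_*^2.
\]
Averaging over $Q$ gives the last bound in \eqref{low}.
\end{proof}

\subsection{Proof of Proposition \ref{p.plant}}\label{sec:4.2}

We use the second moment method for a small power $\lambda$ of a partition function. Powers of $L$ inside the partition function are harmless, because $\lambda\log L\to0$. Powers of $L$ lost in the moment itself would be fatal, so we use \eqref{frac2} with cubes of nearly maximal size.

\medskip
\noindent\textbf{Step 1. Choice of scales.} Let $t_*$ maximize $S(s)s^{-\e}$ over $1\le s\le L^{-\e}t$. This interval is nonempty because $t\ge cS(t)^2$. By \eqref{Sreg} and $t\le L^2$,
\[
S_*\ge L^{-2\e}S(L^{-\e}t)\ge L^{-3\e}S(t)\ge L^\e,\qquad t_*\ge cS_*^2.
\]
By maximality,
\begin{equation}\label{good}
S(s)\le(s/t_*)^\e S_*\qquad(1\le s\le t_*).
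\end{equation}
Put $\lambda=1/S_*$. Since $\lambda<1/2$ and $g$ is continuous, $g(\lambda)=1/t_*$. Taking $s=2^{-1/\e}t_*$ in \eqref{good} shows that $g(2\lambda)\le2^{1/\e}/t_*$.

From now on let $s:=t_*(\log L)^{-3/\e}$. By \eqref{good},
\begin{equation}\label{small}
\lL^2S(s)\log(2s)\le S_*.
\end{equation}
Choose $a\in[\frac12\sqrt{sS_*},\sqrt{sS_*}]$ with $L/a\in\Z$. Then $1\le a\le s$. Set
\[
M:=(\log\log L)^3,\qquad t_j:=2^js,\qquad r_j:=C_0\sqrt{t_jS_*},
\]
and let $J$ be the first index with $t_J\ge Mt_*$. Then $J\le C\log\log L$, and $r_J=L^{o(1)}a=o(L)$.

\medskip
\noindent\textbf{Step 2. The route.} The cube $Q$ may touch the boundary. Choose cubes $Q_0,\dots,Q_{J+1}$ of side $a$ such that $Q_j$ is within $Cr_j$ of $Q$ and at distance more than $r_j$ from the walls. The route visits
\[
Q,\ Q_0,\ Q_1,\ \dots,\ Q_{J+1},\ \dots,\ Q_1,\ Q_0,\ Q.
\]
It consists of two kinds of pieces, which occupy consecutive time intervals.
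\begin{itemize}[leftmargin=20pt]
\item A \emph{leg} joins $Q_j$ and $Q_{j+1}$, in either direction, and lasts for time $t_j$. Its weight is the integral of $\cK_{t_j}^{r_j}$ over both cubes.
\item A \emph{connector} lasts for time $s$. One leads from $Q$ to $Q_0$, one leads from $Q_0$ back to $Q$, and one joins a cube to itself between any two consecutive legs. Its weight is the essential infimum of $\cK_s^r$ over both cubes, where $r=C_1\sqrt{sS(s)}$.
\end{itemize}
Let $v$ be the total duration, so that $Mt_*\le v\le CMt_*$. Let $Y$ be the product of the weights. The factors are independent, increasing in $\eta$, and depend only on $\eta$ within $Cr_J$ of $Q$. By the Chapman--Kolmogorov equation and continuity, $\cK_v\ge Y$ on $Q\times Q$. Hence
\[
\m A_Q:=\{Y\ge e^{\mu v+S_*}\}
\]
is increasing and satisfies (ii) and (iii).

\medskip
\noindent\textbf{Step 3. Its probability.} Let $\Xi:=(Ye^{-\mu v})^\lambda$, so that $\m A_Q=\{\Xi\ge e\}$. The endpoints of a connector satisfy $|x-y|^2/2s\le CS_*$. By Proposition \ref{p.ker} and \eqref{small}, its weight is at least $e^{\mu s-CS_*}$ with probability at least $1/2$. So its $\lambda$-th moment is at least $ce^{\lambda\mu s}$.

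The paths of a leg form an interior family, and their endpoints satisfy $p_{t_j}(x-y)\ge L^{-C}e^{-CS_*}$. By \eqref{frac2}, the $\lambda$-th moment of its weight is at least $c2^{-jd/2}e^{t_j\gamma(\lambda)}$. Since $t_Jg(\lambda)\ge M$, multiplying over the pieces gives
\[
\Ex\,\Xi\ge e^{M-CJ^2}\ge2e.
\]
On the other hand, $Y\le\cK_v(x,x)$ for $x\in Q$, and $v/\lambda\le L^2$. So \eqref{mom} gives $\Ex\,\Xi^2\le Ce^{vg(2\lambda)}\le e^{CM}$. By the Paley--Zygmund inequality, $\Pr(\m A_Q)\ge e^{-CM}=L^{-o(1)}$. This is (i).\qed

\section{Upper bounds for the relaxation time and the width}\label{sec:5}

In this section we prove Propositions \ref{p.sync} and \ref{p.width}. Both rest on an estimate for two polymers in the same environment.

\subsection{Exchanging two polymers}

Fix a final time $b$ and a continuous $f>0$, and put $h_s=\log\cK_{s,b}f$. Given the noise, the polymer with terminal weight $f$ is the Markov process on $D_L$ with transition densities
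\[
P_{s,s'}(x,y)=\cK_{s,s'}(x,y)\,e^{h_{s'}(y)-h_s(x)}.
\]
Let $m_s^x$ be its law at time $s$ when it starts from $x$ at time $0$. For two starting points $x,y$, define
\[
U_s:=m_s^x\otimes m_s^y-m_s^y\otimes m_s^x,\qquad\m N:=\{(z,z'):\dist(z,z')\le1\}.
\]
We write $\|\cdot\|$ for the total mass of the absolute value of a signed measure. Then
\begin{equation}\label{UV}
\|m_s^x-m_s^y\|\le\|U_s\|\le2\|m_s^x-m_s^y\|.
\end{equation}
The measure $U_s$ evolves by a Markov kernel, so $\|U_s\|$ is nonincreasing, and it is at most $2$.

\begin{lemma}\label{l.exch}
Fix $A_0$ and let $T_L\le b\le L^{A_0}$. W.o.p., for all $f$, $x$ and $y$,
\[
\int_0^{b-T_L}|U_s|(\m N)\,ds\le e^{C\lL}=L^{o(1)}.
\]
\end{lemma}

\begin{proof}
Call $s\in[0,b-T_L-1]$ \emph{good} if, for all $z,w\in D_L$ and all $f$,
\[
\big|\log\cK_{s,s+1}(z,w)-\mu+\tfrac12\dist(z,w)^2\big|\le\lL,\qquad|h_{s+1}(z)-h_{s+1}(w)|\le C\lL^2+\tfrac14\dist(z,w)^2.
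\]
By Proposition \ref{p.ker} and Lemma \ref{l.mod}, each $s$ is good w.o.p. By Fubini's theorem and Markov's inequality, w.o.p.\ the other times have Lebesgue measure at most $1$.

Let $s$ be good and write $P_z=P_{s,s+1}(z,\cdot)$. Comparing with the mass of the unit ball around $z$, we find $P_z(w)\le e^{C\lL^2-\dist(z,w)^2/4}$. So there is a constant $C_2$ such that, for $(z,z')\in\m N$, both $P_z$ and $P_{z'}$ give mass at least $1/2$ to the ball of radius $C_2\lL$ around $z$.

On this ball, $\cK_{s,s+1}(z,\cdot)$ and $\cK_{s,s+1}(z',\cdot)$ are within a factor $e^{C\lL}$ of each other. The same is then true of the two normalizing constants, and hence of $P_z$ and $P_{z'}$. Therefore $\|P_z\wedge P_{z'}\|\ge e^{-C\lL}$, and
\[
\tfrac12\|P_z\otimes P_{z'}-P_{z'}\otimes P_z\|\le1-\|P_z\wedge P_{z'}\|^2\le1-e^{-C\lL}.
\]
Since $U_s$ is antisymmetric, $U_{s+1}=\frac12\int(P_z\otimes P_{z'}-P_{z'}\otimes P_z)\,U_s(dz,dz')$. It follows that
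\[
|U_s|(\m N)\le e^{C\lL}\big(\|U_s\|-\|U_{s+1}\|\big).
\]
The last bracket is nonnegative for every $s$, and its integral over $s$ is at most $2$. The remaining times contribute at most $4$.
\end{proof}

\subsection{Proof of Proposition \ref{p.sync}}

Let $n=\lceil L^{24\delta}\rceil$, $b=(n+2)T_L$ and $I=[T_L,b-T_L]$. Let $\langle\cdot\rangle$ be the Gibbs average over two independent polymers on $I$, with Lebesgue measure at both ends. The partition function of one such polymer is $Z=\iint\cK_{T_L,b-T_L}$. With $O$ the overlap \eqref{cov} on $I$, define
\[
D:=-\log\big\langle e^{-O(X,X')}\big\rangle\ge0.
\]

\noindent\textbf{Step 1. Two polymers overlap.} We claim that
\begin{equation}\label{meet}
\Pr(D\ge L^\delta S_L)\ge cL^{-20\delta}.
\end{equation}
On pairs of paths, consider the Gaussian field $\til H(X)+\til H(X')-O(X,X')$. Its exponential has mean one, and its partition function is $Z^2e^{-D}$. Its covariance at $(X,X')$ and $(Y,Y')$ is
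\[
O(X,Y)+O(X',Y')+O(X,Y')+O(X',Y)\ge O(X,Y)+O(X',Y').
\]
The right side is the covariance for two independent environments. So \ref{G1} gives $\Ex\Phi(Z^2e^{-D})\le\Ex\Phi(ZZ')$ for concave $\Phi\ge0$, where $Z'$ is an independent copy of $Z$.

Let $N=\log Z-\Ex\log Z$, and define $N'$ in the same way. Take $\Phi(q)=\log(1+qe^{-2\Ex\log Z})$. Since $y_+\le\log(1+e^y)\le y_++\log2$, we obtain
\[
\Ex(2N-D)_+\le\Ex(N+N')_++\log2.
\]
Subtract both sides from $\Ex(2N)_+=\Ex N_++\Ex N'_+$. This yields
\begin{equation}\label{bk}
\Ex[D\wedge2N_+]\ge2\,\Ex[N_+\wedge N'_-]-\log2.
\end{equation}

By Proposition \ref{p.dec} and the assumption on $\sigma_L^2$,
\[
\|N\|_2\ge\tfrac12L^{-\delta/2}\sqrt n\,S_L,\qquad\|N\|_4\le L^\delta\|N\|_2.
\]
H\"older's inequality gives $\Ex N_\pm=\frac12\|N\|_1\ge\frac12L^{-2\delta}\|N\|_2$. By the Paley--Zygmund inequality, each of $N_+$ and $N'_-$ exceeds $\frac14L^{-2\delta}\|N\|_2$ with probability at least $cL^{-4\delta}$. So the right side of \eqref{bk} is at least $cL^{-10\delta}\|N\|_2$, which exceeds $2L^\delta S_L$. A second use of the Paley--Zygmund inequality, for $D\wedge2N_+$, proves \eqref{meet}.

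\medskip
\noindent\textbf{Step 2. Arbitrary endpoints.} W.o.p., for all $x$ and $f$, the functions $\log\cK_{T_L}(x,\cdot)$ and $h_{b-T_L}$ have oscillation at most $S_L\log^3L$. Call the block $[0,b]$ \emph{successful} if this holds, the conclusion of Lemma \ref{l.exch} holds, and $D\ge L^\delta S_L$. A block is successful with probability at least $cL^{-20\delta}$.

Fix a successful block and any $f,x,y$. Let $\mathbf P$ be the law of a pair $\mathbf X$ of independent polymers, started from $(x,y)$ if $\varsigma=1$ and from $(y,x)$ if $\varsigma=-1$, where $\varsigma$ is a fair sign. The law of $\mathbf X$ on $I$ has density at most $e^{4S_L\log^3L}$ with respect to $\langle\cdot\rangle$. Let $\mathcal T=\int_I\ind_{\m N}(\mathbf X_s)\,ds$ and $K=L^{\delta/2}$. Since $O\le R(0)\mathcal T$,
\begin{equation}\label{close}
\mathbf P(\mathcal T<K)\le\exp\big(R(0)K+4S_L\log^3L-D\big)\le\tfrac14.
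\end{equation}

\medskip
\noindent\textbf{Step 3. Loss of memory.} For $s\in I$, set
\[
\zeta_s:=\frac1K\,\ind_{\m N}(\mathbf X_s)\,\ind\Big\{\int_s^{b-T_L}\ind_{\m N}(\mathbf X_{s'})\,ds'<K\Big\}.
\]
This depends only on the path from time $s$ onwards, and $\int_I\zeta_s\,ds=1\wedge(\mathcal T/K)$. Let $\Psi$ be a function of $\mathbf X_b$ with $|\Psi|\le1$. By the Markov property at time $s$,
\[
\big|\E[\varsigma\Psi\zeta_s]\big|\le\frac1{2K}|U_s|(\m N).
\]
Integrate over $s$ and take the supremum over $\Psi$. By \eqref{close} and Lemma \ref{l.exch},
\[
\tfrac12\|U_b\|=\sup_\Psi\E[\varsigma\Psi]\le\mathbf P(\mathcal T<K)+\frac{e^{C\lL}}{2K}\le\frac12.
\]
By \eqref{UV}, the laws $m_b^x$ and $m_b^y$ are within $1/2$ in total variation, for every terminal weight.

\medskip
\noindent\textbf{Step 4. Contraction.} Given $f_0,f_1>0$, put $f_\theta=f_0^{1-\theta}f_1^\theta$. Then
\[
\frac d{d\theta}\log\frac{\cK_bf_\theta(x)}{\cK_bf_\theta(y)}=\int\log\frac{f_1}{f_0}\,d(m_b^x-m_b^y),
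\]
where the polymers have terminal weight $f_\theta$. So on a successful block,
\[
\osc\log\frac{\cK_bf_1}{\cK_bf_0}\le\frac12\osc\log\frac{f_1}{f_0}.
\]
On any other block the oscillation does not increase. Take $\lceil L^{21\delta}\rceil$ consecutive blocks, followed by an interval of length $T_L$. The total length is less than $L^{50\delta}T_L$. W.o.p.\ the last interval reduces every oscillation to at most $2S_L\log^3L$. By independence, w.o.p.\ at least $cL^\delta$ blocks are successful. Since \eqref{cross} is invariant under transposition, the proposition follows.\qed

\subsection{Proof of Proposition \ref{p.width}}

Here $D_L$ is the torus. By \eqref{extra} and $S_L^2\le CT_L$, Proposition \ref{p.sync} applies with $\delta=d+1$. Let $t=L^{50(d+1)}T_L$ and $b=t+T_L$, and take the terminal weight $f=1$. If $\Delta_t\le L^{-10}$, then $\|U_s\|\le CL^{-10}$ for $s\ge t$, by \eqref{cross} and \eqref{UV}. Together with Lemma \ref{l.exch} and the bound $\|U_s\|\le2$, this gives
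\begin{equation}\label{total}
\sup_{x,y}\ \Ex\int_0^b|U_s|(\m N)\,ds\le L^{o(1)}.
\end{equation}

Write $h(x)=\log\cK_b1(x)=\log\E\,e^{\til H(x+B)}$, where $B$ is now a Brownian motion. For fixed $B$, the field $x\mapsto\til H(x+B)$ is Gaussian and smooth, with moment bounds that do not depend on $B$. So $h$ is differentiable in $L^2(\Pr)$, and
\[
\nabla h(x)=\E\Big[e^{\til H(X)-h(x)}\int_0^b\nabla\xi(X_s,s)\,ds\Big],\qquad X=x+B.
\]
The covariance of the last integral with $\til H(Y)$ is
\[
\mathcal J(X,Y):=\int_0^b\nabla R(X_s-Y_s)\,ds,
\]
where $R$ is viewed as a function on the torus. Let $\langle\cdot\rangle_{x,y}$ denote the average over independent polymers started from $x$ and $y$. Gaussian integration by parts gives
\[
\Ex[h(y)\nabla h(x)]=\Ex\langle\mathcal J(X,Y)\rangle_{x,y}+\Ex\Big[h(y)\big\langle\mathcal J(X,X)-\mathcal J(X,Y)\big\rangle_{x,x}\Big].
\]
Because $\mathcal J$ is antisymmetric, the last term vanishes. For the same reason,
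\[
\big|\langle\mathcal J(X,Y)\rangle_{x,y}\big|=\frac12\Big|\int_0^b\!\!\int\nabla R(z-z')\,U_s(dz,dz')\,ds\Big|\le C\int_0^b|U_s|(\m N)\,ds.
\]
By \eqref{total}, the function $x\mapsto\Ex[h(x)h(y)]$ is $L^{o(1)}$-Lipschitz. Translation invariance then gives
\[
\Ex(h(x)-h(y))^2=2\big(\Ex h(y)^2-\Ex[h(x)h(y)]\big)\le L^{o(1)}\,\dist(x,y).
\]

Finally, $\log\cK_b\rho'$ has the stationary law modulo constants, and $\osc(\log\cK_b\rho'-h)\le\Delta_b$. We have $\Delta_b\le L^{-10}$ w.o.p., and always $\Delta_b\le4\Theta_{T_L}+CS_L$. So $\Ex\Delta_b^2\le1$, and $W_L^2\le L^{1+o(1)}$.\qed

\appendix

\section{Moment bounds for the polymer}\label{app}

If $\nu$ is a probability measure on paths of duration $t$, and $Z$ is $\int e^H\,d\nu$ or $\int e^{\til H}\,d\nu$, then Jensen's inequality gives
\begin{equation}\label{crude}
\Ex Z^{2}\le e^{Ct},\qquad\Ex Z^{-2}\le e^{Ct},\qquad\Ex\log Z\ge-\tfrac12R(0)t.
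\end{equation}

\begin{proof}[Proof of Lemma \ref{l.reg}]
The proof is the same for both fields. Let $w,w'$ be in the cube and put $q=|w-w'|$. For a given bridge $B$, let $X$ and $X'$ be the paths with endpoints $w$ and $w'$. The difference $G=H(X')-H(X)$ is a centered Gaussian with variance at most $Ctq^2$. We have $e^{F_t^r(w')-F_t^r(w)}=\langle e^G\rangle$, where $\langle\cdot\rangle$ is the Gibbs average at $w$. For $p\ge1$, Jensen's inequality, the Cauchy--Schwarz inequality and \eqref{crude} give
\[
\Ex e^{p(F_t^r(w')-F_t^r(w))}\le\Ex\langle e^{pG}\rangle\le e^{Ct(1+p^2q^2)}.
\]
Take $p=cy/q$ with $y$ large, and then exchange $w$ and $w'$. We get $\Pr(|F_t^r(w')-F_t^r(w)|>ytq)\le2e^{-cy^2}$. Dudley's chaining bound provides a continuous version and the stated estimate.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.frac}]
\textbf{Step 1. Coarse graining.} Let $0<a\le\sqrt{t/\lambda}$, and let $Q_z$, $z\in a\Z^d$, be the cubes of side $a$. Decompose $p_{nt}(0)e^{F_{nt}(0,0)}$ according to the cubes visited at the times $t,2t,\dots$, and bound each kernel by its supremum on the two cubes involved. Use the subadditivity of $q\mapsto q^\lambda$, independence and \ref{G4}, and let $n\to\infty$. This gives
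\[
e^{t\gamma(\lambda)}\le\sum_{z\in a\Z^d}\Big(a^d\sup_{x\in Q_0,\,y\in Q_z}p_t(x-y)\Big)^\lambda\ \Ex\sup_{Q_0\times Q_0}e^{\lambda F_t}.
\]
We have $(a/\sqrt t)^{d\lambda}\le\lambda^{-d\lambda/2}\le C$ and $|x-y|^2\ge|z|^2/2-da^2$. So the $z$-th coefficient is at most $Ce^{-\lambda|z|^2/4t}$. Hence, for any cubes $Q,Q'$ of side $a$,
\begin{equation}\label{sup}
\Ex\sup_{Q\times Q'}e^{\lambda F_t}\ge c\,(\lambda a^2/t)^{d/2}e^{t\gamma(\lambda)}.
\end{equation}

\medskip
\noindent\textbf{Step 2. Removing the supremum.} For \eqref{frac2}, let $Z=\avg_{Q\times Q'}e^{F_t}$. Split $Q\times Q'$ into at most $Ct^{6d}$ equal cubes of side at most $t^{-2}$, and let $\Omega$ be the largest oscillation of $F_t$ on one of them. Then $\sup e^{F_t}\le Ct^{6d}e^\Omega Z$. For \eqref{frac1}, take $a=t^{-2}$ and $Z=e^{F_t(0,0)}$, so that $\sup e^{F_t}\le e^\Omega Z$.

In both cases Lemma \ref{l.reg} gives $\Pr(\Omega>y)\le Ct^{6d}e^{-cy^2t^2}$. For a large constant $y_0$, the Cauchy--Schwarz inequality and \eqref{crude} give
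\[
\Ex[Z^\lambda e^{\lambda\Omega};\ \Omega>y_0]\le e^{-R(0)t/2}\le\Ex Z^\lambda.
\]
Thus $\Ex[Z^\lambda e^{\lambda\Omega}]\le C\,\Ex Z^\lambda$. With \eqref{sup}, this proves both bounds for $r=\infty$.

\medskip
\noindent\textbf{Step 3. Restricting to a tube.} For an event $\m E$ of the bridge $B$, write $Z[\m E]$ for the part of $Z$ that comes from $\m E$. In L\'evy's construction, $B$ is a sum of tent functions with independent standard Gaussian coefficients. At level $j\ge0$ there are $2^j$ tents per coordinate, with disjoint interiors and height $2^{-j/2-1}\sqrt t$. So if $\sup|B|>r$, some coefficient at some level $j$ exceeds $y_j:=c2^{j/4}r/\sqrt t$ in absolute value.

Let $G$ be one coefficient. By the Cameron--Martin formula, inserting the factor $e^{yG-y^2/2}$ in $Z$ shifts $B$ by a deterministic path. By \ref{G4}, this does not change the law of $Z$. Since $\ind\{G>y\}\le e^{yG-y^2}$, we get $\Ex Z[G>y]^\lambda\le e^{-\lambda y^2/2}\,\Ex Z^\lambda$. By subadditivity,
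\[
\Ex Z[\textstyle\sup|B|>r]^\lambda\le\displaystyle\sum_{j\ge0}2d\,2^je^{-\lambda y_j^2/2}\ \Ex Z^\lambda\le\tfrac12\Ex Z^\lambda,
\]
provided that $\lambda r^2/t\ge C_0^2$ with $C_0$ large. Subadditivity once more gives $\Ex Z[\sup|B|\le r]^\lambda\ge\frac12\Ex Z^\lambda$.
\end{proof}

\end{document}
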